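\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\ }

\begin{document}

\title[Lack of selection for the harmonic map heat flow]{On the lack of selection by Ginzburg--Landau regularization for the harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak solutions of the harmonic map heat flow are classically obtained as subsequential limits of Ginzburg--Landau flows. We prove that the full limit need not exist, even for an open set of smooth data. In each dimension $d\ge3$ we construct a smooth closed target and an open set of data, with no symmetry assumption, which blow up at a single point. Past the blow up time, the Ginzburg--Landau flows oscillate as $\ve\to0$ and accumulate on a continuum of weak solutions.
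\end{abstract}

\subjclass[2020]{35K58, 58E20, 35A02, 35B44}
\keywords{harmonic map heat flow, Ginzburg--Landau regularization, selection principle}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation and its regularization}
Let $N\subset\R^k$ be a smooth closed submanifold, with nearest point projection $\Pi$. A map $u(t,x)$ from $[0,T)\times\R^d$ to $N$ solves the harmonic map heat flow if
\begin{equation}\label{HM}
\pd_tu-\Delta u=-D^2\Pi(u)(\nabla u,\nabla u),\qquad u(0)=u_0 .
\end{equation}
We work throughout in the supercritical range $d\ge3$.

Smooth solutions may blow up, and the standard way of continuing them is to relax the constraint $u\in N$. Fix a smooth nondecreasing $\chi$ with $\chi(s)=s$ for $s\le1$ and $\chi(s)=2$ for $s\ge4$. Call $r_0>0$ \emph{admissible} if $\Pi$ is well defined and smooth on the $3r_0$-neighbourhood of $N$. The Ginzburg--Landau flow
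\begin{equation}\label{GL}
\pd_tu^\ve-\Delta u^\ve+\frac1{\ve^2}\nabla F(u^\ve)=0,\qquad u^\ve(0)=u_0,\qquad
F(u)=\frac{r_0^2}2\,\chi\Big(\frac{\dist(u,N)^2}{r_0^2}\Big),
\end{equation}
has a unique global bounded solution. Chen and Struwe~\cite{CS} showed that, for smooth data of finite energy, a subsequence of $(u^\ve)$ converges to a partially regular weak solution of~\eqref{HM}; see also~\cite{Chen,Struwe,LW}.

\subsection{Uniqueness and selection}
Weak solutions of~\eqref{HM} are not unique (Coron~\cite{Coron}), and imposing the monotonicity formula or the local energy inequality does not repair this. For singular data, this follows from the works of Germain--Rupflin~\cite{GR}, Germain--Ghoul--Miura~\cite{GGM} and Li~\cite{Li}. Ilmanen~\cite{Ilmanen} describes examples, due to Angenent, Ilmanen and Vel\'azquez, of non-unique evolution after an isolated singularity.

Germain, Ghoul and Miura ask whether some meaningful criterion restores uniqueness, and they point to a candidate: the limit $\ve\to0$ itself, in analogy with vanishing viscosity for scalar conservation laws. They prove that the Ginzburg--Landau limit singles out one solution, for short times, for a class of singular corotational maps from $\R^d$ to $\Sp^d$, $d=5,6$. This leads to the following question: {\bf does the Ginzburg--Landau regularization select a solution, at least for generic smooth data?}

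\subsection{Obtained results}
The answer is negative in every supercritical dimension.

\begin{theorem}\label{main}
Let $d\ge3$. There exist a smooth submanifold $N\subset\R^k$ diffeomorphic to $\Sp^d\times\Sp^2$, an admissible $r_0$, constants $c,t_*>0$, and an open set $\mathcal U\subset C^1_b(\R^d;N)$, containing smooth maps which are constant outside a ball, such that the following holds for every $u_0\in\mathcal U$.
\begin{itemize}
\item[(i)] The classical solution $u$ of~\eqref{HM} blows up at a finite time $T$ and at a single point $x_*$, with $\|\nabla u(t)\|_\infty\asymp(T-t)^{-1/2}$. As $\ve\to0$, $u^\ve\to u$ locally uniformly on $[0,T)\times\R^d$.
\item[(ii)] Let $\ve_j=\exp(-e^{\pi j})$. For every $t\in(T,T+t_*)$,
$$
\liminf_{j\to\infty}\big\|u^{\ve_{j+1}}(t)-u^{\ve_j}(t)\big\|_{L^2(B(x_*,1))}\ge c\,(t-T)^{d/4}.
$$
\end{itemize}
Both statements remain true if the datum in~\eqref{GL} is replaced by any $u_0^\ve\to u_0$ in $C^1_b(\R^d;N)$.
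\end{theorem}

\begin{corollary}\label{cor}
For $u_0\in\mathcal U$, the limit points of $u^\ve$ in $L^2_{\rm loc}([0,\infty)\times\R^d)$ as $\ve\to0$ form a compact connected set with more than one element. In particular, every smooth $u_0\in\mathcal U$ of finite energy has a continuum of Chen--Struwe solutions.
\end{corollary}

\begin{remark}
The sequence $\ve_j$ is the same for all data. Thus convergence is not restored by perturbing the datum, by drawing it at random in $\mathcal U$, or by approximating it as $\ve\to0$.
\end{remark}

\begin{remark}
The submanifold $N$ and the radius $r_0$ are produced by the proof, and $N$ is not real analytic. We do not decide whether $u^\ve$ converges for smooth data when the target is analytic, for instance a round sphere.
\end{remark}

\subsection{The mechanism}
The target is a perturbation of a product $B\times\Sigma$, so that $u$ has a component $b\in B$ and a small planar component $p$.
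\begin{itemize}
\item The component $b$ blows up along a self-similar shrinker which is stable under all perturbations. The flow~\eqref{GL} follows it down to the scale $\ve$.
\item Meanwhile $p$ turns slowly around a circle. Its angle at scale $\ve$ is about $\log\log(1/\ve)$.
\item After the blow up, on an expanding shell around $x_*$, $b$ enters a part of $B$ which it had not visited before. There the geometry of $N$ acts on $p_1$ as a strong double well. The sign which $p_1$ had at scale $\ve$ is trapped in the shell and carried up to scale one.
\end{itemize}
We never need to know how~\eqref{GL} resolves the singularity of $b$, nor what happens inside the shell.

\subsection{Related results}
\subsubsection{Lack of selection}
For transport equations with a prescribed rough drift, smoothing and vanishing diffusion can fail to select a solution; see Ciampa--Crippa--Spirito~\cite{CCSp}, Colombo--Crippa--Sorella~\cite{CCSo} and Huysmans--Titi~\cite{HT}. Drivas and Mailybaev~\cite{DM} study selection after blow up for singular ODEs. Dahne and \v Sver\'ak~\cite{DS} prove non-uniqueness after blow up for particular smooth data for the complex Ginzburg--Landau equation. In Theorem~\ref{main} the equation is an autonomous gradient flow with smooth coefficients, and the failure of selection is stable under perturbations of the data.

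\subsubsection{Origin of the ingredients}
Stable shrinkers are known within the corotational class~\cite{BDS,GKS,AKS}. Adapting a rotationally symmetric target to the profile is an idea of Glogi\'c, Kistner and Sch\"orkhuber~\cite{GKS}, and the compact perturbation argument in Lemma~\ref{onestep} is similar to one in~\cite{AKS}. White~\cite{White} and Topping~\cite{Topping} used non-analytic warped targets to make singularities wind, and our potential $V$ is of this kind. The pinning of interfaces by inhomogeneities is classical, see for instance~\cite{KS}.

\subsection{Plan of this paper}
Section~\ref{sec2} constructs the shrinker, and Section~\ref{sec3} the target and the data. Section~\ref{sec4} follows $u^\ve$ down to the scale $\ve$ and describes it away from the singular point. The proof is completed in Section~\ref{sec5}. Regularity estimates for~\eqref{GL} are proved in the appendix.

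\subsection{Notations and conventions}
We write $n=d-1$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The backward parabolic cylinder of radius $R$ with top centre $z$ is $Q_R(z)$. The energy density of~\eqref{GL} is $e=\frac12|\nabla u|^2+\ve^{-2}F(u)$. Rescaling by $r$ means replacing $u$ by $u(r^2t,rx)$, which replaces $\ve$ by $\ve/r$. We set $\mathcal O=\Delta-\frac12y\cdot\nabla$. Constants in $\lesssim$ and $\asymp$ are independent of the parameters under discussion, and dependence is shown by subscripts, as in $C_A$.

\section{A shrinker which is stable without symmetry}\label{sec2}

Let $B$ be a $d$-sphere with metric $dh^2+g(h)^2d\omega^2$, where $h$ is the distance to the north pole and $\omega\in\Sp^n$. Let $\ph(\rho\omega)=(f(\rho),\omega)$. Then $\ph(x/\sqrt{-t})$ solves the harmonic map heat flow if and only if
\begin{equation}\label{ode}
f''+\Big(\frac n\rho-\frac\rho2\Big)f'=\frac{n\,(gg')(f)}{\rho^2}.
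\end{equation}
Such a $\ph$ is a critical point of $\int|\nabla\ph|^2e^{-|y|^2/4}dy$. The linearization $\mathcal L$ of the flow in self-similar variables is self-adjoint for the Gaussian weight, and $\mathcal E(X)=-\langle\mathcal LX,X\rangle$ is the second variation. The \emph{symmetry modes} are $y\cdot\nabla\ph$, the $\pd_i\ph$, and the infinitesimal rotations of $\ph$. Their eigenvalues are $1$, $\frac12$ and $0$.

\begin{proposition}\label{shrinker}
There exist a smooth metric on $B$, a smooth $\ph$ as above, and $\kappa>0$, such that:
\begin{itemize}
\item[(i)] $f$ increases from $0$ to a limit $h_\infty$, $g(h_\infty)>0$, and $gg'=-\kappa$ near $h_\infty$. The map $\ph(x/\sqrt{-t})$ extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$, and $|\nabla^j\ph|\lesssim_j\langle y\rangle^{-j}$.
\item[(ii)] Every eigenfunction of $\mathcal L$ with nonnegative eigenvalue is a combination of symmetry modes.
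\end{itemize}
\end{proposition}

\subsection{Construction of the profile}
We prescribe $f$ and solve for $g$. In terms of $H=(f')^2$ and $G=g(f)^2$, equation~\eqref{ode} reads
\begin{equation}\label{GH}
nG'=\rho^2H'+(2n\rho-\rho^3)H.
\end{equation}
Fix a smooth $G_0(s)$, equal to $s^2$ on $[0,\frac14]$ and constant on $[\frac12,\infty)$, with $0\le sG_0'\le2G_0$. The function $H_0(s)=ns^{-2n}\int_0^s\sigma^{2n-2}G_0'(\sigma)\,d\sigma$ equals $1$ on $[0,\frac14]$ and $c_0^2s^{-2n}$ on $[\frac12,\infty)$, with $c_0>0$. Let $\chi_0$ be a smooth cutoff, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, and let
$$
\Theta(\rho)=\frac1Ie^{\rho^2/4}\int_\rho^\infty s^{n-2}e^{-s^2/4}ds,\qquad I=\int_0^\infty s^{n-2}e^{-s^2/4}ds .
$$
For small $\eta>0$, define $f$ by $f(0)=0$ and
$$
f'(\rho)=\eta^{-1}\sqrt{H_0(\rho/\eta)}\,\big[1+\chi_0(\rho/\eta)(\Theta(\rho)-1)\big],
$$
and define $G$ by~\eqref{GH} and $G(0)=0$. In the variable $s=\rho/\eta$ one sees that, uniformly as $\eta\to0$,
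\begin{equation}\label{inner}
H\asymp\frac G{\rho^2}\asymp\eta^{-2},\qquad \vartheta:=\frac{\rho G'}G=\frac{sG_0'(s)}{G_0(s)}+o(1)\qquad\mbox{for }0<\rho\le\eta .
\end{equation}
For $\rho\ge\eta$ we have $f'=c_0\eta^{n-1}\rho^{-n}\Theta$. With $\kappa=c_0\eta^{n-1}/(nI)$, this gives
\begin{equation}\label{outer}
G'=-2\kappa f',\qquad f'=\frac{2n\kappa}{\rho^3}\int_0^\infty\Big(1+\frac{4\sigma}{\rho^2}\Big)^{\frac{n-3}2}e^{-\sigma}d\sigma\qquad\mbox{for }\rho\ge\eta .
\end{equation}
Hence $f'\lesssim\eta^{n-1}\rho^{-n}$ on $[\eta,1]$ and $f'\lesssim\eta^{n-1}\rho^{-3}$ on $[1,\infty)$. So $h_\infty=f(\infty)\lesssim1$, and $G=G_0(1)+o(1)>0$ on $[\eta,\infty)$.

The relation $g(f)^2=G$ defines $g$ on $[0,h_\infty)$. Near $0$ we find $g^2=h^2-\eta^2h^4/(4n)$, so the metric is smooth at the pole. Near $h_\infty$, $g^2$ is affine with slope $-2\kappa$. We continue it affinely a little further, and then close the metric up to a smooth rotationally symmetric sphere. By~\eqref{outer}, $f$ is a smooth function of $\rho^{-2}$ at infinity. This proves (i).

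\subsection{Linear stability}
We prove (ii) for small $\eta$. It suffices to establish the inequalities below for smooth compactly supported variations.

\step{Step 1: Separation of variables.}
Decompose variations in vector spherical harmonics. If $X$ is tangent to $\Sp^n$ and divergence free on each sphere, the integrand of $\mathcal E$ is
$$
G\big(|\pd_\rho X|^2+\rho^{-2}(|\nabla_\omega X|^2-(n-1)|X|^2)\big).
$$
The last bracket integrates over $\Sp^n$ to $2\int|\operatorname{sym}\nabla_\omega X|^2$. So $\mathcal E\ge0$ in this sector, with equality only for rotations.

The remaining sectors are $X=\alpha(\rho)Y\pd_h+\beta(\rho)\nabla_\omega Y$, where $Y$ is a normalized spherical harmonic of degree $l$. Put $\mu=l(l+n-1)$ and $dm=\rho^ne^{-\rho^2/4}d\rho$. Then
\begin{multline}\label{E1}
\mathcal E(X)=\int\Big[(\alpha')^2+\frac{\mu+n(gg')'(f)}{\rho^2}\alpha^2\\
+\mu G\Big((\beta')^2+\frac{\mu-2n+2}{\rho^2}\beta^2\Big)-\frac{4\mu(gg')(f)}{\rho^2}\alpha\beta\Big]dm .
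\end{multline}
Substitute $\alpha=f'a$ and $\beta=c/\rho$, and integrate by parts using the derivative of~\eqref{ode}. With $|X|^2=Ha^2+\mu Gc^2/\rho^2$, we obtain $\mathcal E(X)=\int(J-\frac12|X|^2)\,dm$, where
\begin{equation}\label{E2}
J=H(a')^2+\frac{\mu G}{\rho^2}(c')^2+(\mu-n)\Big(\frac{Ha^2}{\rho^2}+\frac{\mu Gc^2}{\rho^4}\Big)+\frac{G'}{\rho^3}\big(na^2-2\mu ac+\mu c^2\big).
\end{equation}
We show that $\mathcal E$ is positive definite if $l\ge2$, and positive definite on a hyperplane if $l=0$ or $1$. Each of the latter sectors contains a symmetry mode, so this proves (ii).

\step{Step 2: The case $l=0$.}
Impose $\alpha(\eta)=0$. The part $\rho>\eta$ of~\eqref{E1} is $\int_\eta^\infty(\alpha')^2dm$. Since $\rho f'$ is a positive eigenfunction with eigenvalue $1$, the part $\rho<\eta$ equals
$$
\int_0^\eta\Big[\rho^2H\Big(\Big(\frac\alpha{\rho f'}\Big)'\Big)^2-\alpha^2\Big]dm\gtrsim\eta^{-2}\int_0^\eta\alpha^2dm,
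$$
by~\eqref{inner} and Poincar\'e's inequality.

\step{Step 3: The case $l\ge2$.}
Here $\mu\ge2n+2$. The terms of $J$ without derivatives equal
$$
\frac G{\rho^4}\Big[(\mu-n)\frac{\rho^2H}Ga^2+n\vartheta\Big(a-\frac\mu nc\Big)^2+\mu(\mu-n)\Big(1-\frac\vartheta n\Big)c^2\Big].
$$
If $\rho^2H\asymp G$ and $0\le\vartheta\le2$, the bracket is $\gtrsim\mu a^2+\mu^2c^2$: use the first and third terms if $\vartheta\le1$, and the first two otherwise. Its derivative in $\vartheta$ is $O(a^2+\mu^2c^2)$. So~\eqref{inner} gives $J\gtrsim\eta^{-2}|X|^2$ on $(0,\eta]$, uniformly in $l$.

On $[\eta,\infty)$ we undo the integrations by parts. Since $\eta f''(\eta)/f'(\eta)=-n+o(1)$,
\begin{multline*}
\int_\eta^\infty\Big(J-\frac{|X|^2}2\Big)dm=\int_\eta^\infty\Big[(\alpha')^2+\frac{\mu\alpha^2}{\rho^2}+\mu G\Big((\beta')^2+\frac{\mu-2n+2}{\rho^2}\beta^2\Big)+\frac{4\mu\kappa\alpha\beta}{\rho^2}\Big]dm\\
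-\eta^{n-1}e^{-\eta^2/4}\big[(n+o(1))\alpha(\eta)^2+\mu G(\eta)\beta(\eta)^2\big].
\end{multline*}
If $M,\sigma>0$ and $\sigma(\sigma-n+1)<M$, solving the Euler equation shows that, for large $L$,
$$
\int_1^L\big((v')^2+Ms^{-2}v^2\big)s^nds\ge\sigma v(1)^2 .
$$
Apply this on $[\eta,L\eta]$ to $\alpha$, with $M=\frac74(n+1)\le\frac78\mu$ and $\sigma=n+\frac12$, and to $\beta$, with $M=3$ and $\sigma=\frac32$. This absorbs the boundary terms. It leaves at least $\mu\rho^{-2}(\frac18\alpha^2+G\beta^2+4\kappa\alpha\beta)$ in the integrand, which is positive definite since $\kappa\to0$.

\step{Step 4: The case $l=1$.}
Now $J=H(a')^2+nG\rho^{-2}(c')^2+nG'\rho^{-3}(a-c)^2$. Impose $\int_\eta^\infty c\rho^{-2}dm=0$, and set
$$
\mathcal I=\eta^{-2}\int_0^\eta\Big((a')^2+(c')^2+\frac{(a-c)^2}{\rho^2}\Big)dm,\qquad
\mathcal N=\int_\eta^\infty\big((c')^2+c^2\big)\frac{dm}{\rho^2}.
$$
The spectral gap of the measure $\rho^{-2}dm$ on $(\eta,\infty)$ is at least $1$. Indeed, the derivative $v$ of a Neumann eigenfunction with eigenvalue $\lambda$ solves
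$$
-v''-\Big(\frac{n-2}\rho-\frac\rho2\Big)v'+\Big(\frac{n-2}{\rho^2}+\frac12\Big)v=\lambda v,\qquad v(\eta)=0,
$$
and $\rho$ is a positive solution of the same ODE with $\lambda=1$. Therefore
\begin{equation}\label{l1a}
\int_\eta^\infty\frac{nG}{\rho^2}\Big((c')^2-\frac{c^2}2\Big)dm\gtrsim\mathcal N .
\end{equation}
Put $a_0=a(\eta)$. The trace and Cauchy--Schwarz inequalities give, for $\eta\le\rho\le2$,
\begin{equation}\label{traces}
(a_0-c(\eta))^2\lesssim\eta^{3-n}\mathcal I,\qquad(c(\rho)-c(\eta))^2\lesssim\eta^{2-n}\rho\,\mathcal N,\qquad c(\eta)^2\lesssim\eta^{2-n}\mathcal N .
\end{equation}
We have $\vartheta\ge1$ on $(0,\eta/4]$ and $\vartheta\ge-o(1)$ on $[\eta/4,\eta]$. So~\eqref{inner}, \eqref{traces} and Poincar\'e's inequality yield
\begin{equation}\label{l1b}
\int_0^\eta J\,dm\gtrsim\mathcal I,\qquad\int_0^\eta|X|^2dm\lesssim\eta^2\mathcal I+\eta\mathcal N .
\end{equation}
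For the remaining terms, write $\tilde\alpha=f'(a-a_0)$ and $w=a_0-c$. Integrating by parts and using~\eqref{outer},
\begin{align*}
\int_\eta^\infty&\Big[H(a')^2+\frac{nG'}{\rho^3}(a-c)^2-\frac{Ha^2}2\Big]dm\\
&=\int_\eta^\infty\Big[(\tilde\alpha')^2+\frac{n\tilde\alpha^2}{\rho^2}-\frac{2n\kappa}{\rho^3}(2\tilde\alpha w+f'w^2)-f'\tilde\alpha a_0-\frac{Ha_0^2}2\Big]dm\\
&\ge\int_\eta^\infty(\tilde\alpha')^2dm-C\int_\eta^\infty\Big[\Big(\frac{\kappa^2}{\rho^4}+\frac{\kappa f'}{\rho^3}\Big)w^2+(1+\rho^2)Ha_0^2\Big]dm .
\end{align*}
By the bounds on $f'$ and by~\eqref{traces}, the last integral is
$$
\lesssim\eta^{2n-2}\Big(\int_\eta^1\frac{w^2}{\rho^3}d\rho+\mathcal N\Big)+\eta^{n-1}a_0^2\lesssim\eta(\mathcal I+\mathcal N).
$$
With~\eqref{l1a} and~\eqref{l1b}, this gives $\mathcal E\gtrsim\mathcal I+\mathcal N+\int_\eta^\infty(\tilde\alpha')^2dm$. Proposition~\ref{shrinker} is proved, and we now fix $\eta$.

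\subsection{Nonlinear stability with a forcing term}
By Nash's theorem, $B$ embeds isometrically in a flat torus, hence in a round sphere. Multiplying the metric by a constant preserves Proposition~\ref{shrinker}. So we may assume that \emph{$B$ lies in the unit sphere of a Euclidean space $\R^{k-3}$}. Let $\pi$ be the nearest point projection on $B$. Near $B$ set
$$
\Gamma(b)(\xi,\xi)=-D^2\pi(b)(\xi,\xi)-|\xi|^2(b-\pi(b)),
$$
and extend $\Gamma$ smoothly with compact support. Let $\mathcal X$ be the space of $C^1$ maps $v:\R^d\to\R^{k-3}$ for which $\|v\|=|v(0)|+\|\nabla v\|_\infty$ is finite. The group $SO(d)$ acts on $B$ by isometries.

\begin{lemma}\label{onestep}
There exist $S\ge3$ and $C>0$ with the following property. Let $t_1\le1-e^{-S}$, and let $b:[0,t_1]\times\R^d\to B$ have bounded gradient. Assume that
$$
\sigma=\|b(0)-\ph\|\quad\mbox{and}\quad\sigma'=\|\pd_tb-\Delta b-\Gamma(b)(\nabla b,\nabla b)\|_\infty
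$$
are sufficiently small. Then $\|b(t,\sqrt{1-t}\,\cdot)-\ph\|\le C(\sigma+\sigma')$ for $t\le t_1$. If $t_1=1-e^{-S}$, there are $R\in SO(d)$, $x'\in\R^d$ and $\ell'>0$ such that
$$
|x'|+|e^{S/2}\ell'-1|\le C\sigma,\qquad\|Rb(t_1,x'+\ell'\,\cdot)-\ph\|\le\tfrac12\sigma+C\sigma'.
$$
\end{lemma}

\begin{proof}
Use the variables $s=-\log(1-t)$ and $y=x/\sqrt{1-t}$. Since $|v|\lesssim\langle y\rangle\|v\|$ and $|\nabla\ph|\lesssim\langle y\rangle^{-1}$, the difference $v=b-\ph$ solves
\begin{equation}\label{veq}
\pd_sv=Lv+O_{L^\infty}(\|v\|^2+\sigma'),\qquad L=\mathcal O+\mathcal K,\qquad|\mathcal Kv|\lesssim\langle y\rangle^{-1}\|v\|,
\end{equation}
where $\mathcal K$ is the linearization of the $\Gamma$ term.

\step{Step 1: The semigroup.}
By Mehler's formula, $e^{s\mathcal O}$ is the sum of a rank one operator and an operator of norm $\lesssim e^{-s/2}$ on $\mathcal X$. It maps $L^\infty$ to $\mathcal X$ with norm $\lesssim1+s^{-1/2}$. So Duhamel's formula defines $e^{sL}$, with the same smoothing property on bounded time intervals. The operator $e^L-e^{\mathcal O}$ is compact, since it maps the unit ball to a bounded set of maps whose gradients are equicontinuous and decay uniformly at infinity. Hence the essential spectral radius of $e^L$ is at most $e^{-1/2}$. The spectral projection $P_0$ of $e^L$ for $\{|z|\ge1\}$ thus has finite rank, and $\|e^{sL}(1-P_0)\|\lesssim e^{-cs}$ for some $c>0$.

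An element of the range of $P_0$ generates a solution $v(s)$, $s\in\R$, which grows at most polynomially as $s\to-\infty$. For unforced solutions with values near $B$, the normal part $\nu=b-\pi(b)$ satisfies $(\pd_t-\Delta)|\nu|^2=-2|\nabla\nu|^2-2|\nabla b|^2|\nu|^2$. At the linear level, the normal component $v^\perp$ therefore satisfies
$$
(\pd_s-\mathcal O)|v^\perp|^2=-2|\nabla v^\perp|^2-2|\nabla\ph|^2|v^\perp|^2 .
$$
Its Gaussian $L^2$ norm decays exponentially in $s$, which forces $v^\perp=0$. So $\pd_sv=\mathcal Lv$, and Proposition~\ref{shrinker} shows that the range of $P_0$ is spanned by the symmetry modes.

\step{Step 2: Modulation.}
By~\eqref{veq}, $v(s)=e^{sL}v(0)+O_S(\sigma^2+\sigma')$ in $\mathcal X$ for $s\le S$. This gives the first assertion. The symmetry modes are tangent to the $C^2$ family $R^{-1}\ph((\cdot-z)/\ell)$ in $\mathcal X$. So $\ph+e^{SL}P_0v(0)$ is within $O_S(\sigma^2)$ of a member of this family with $|z|+|\ell-1|\lesssim_S\sigma$. Undoing this translation, dilation and rotation multiplies the norm of the remainder by a constant independent of $S$. For the rotation, this follows by extending $R$ smoothly off $B$ and using $|\nabla\ph|\lesssim\langle y\rangle^{-1}$. The new distance to $\ph$ is at most $Ce^{-cS}\sigma+C_S(\sigma^2+\sigma')$, and it remains to take $S$ large.
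\end{proof}

\section{The target and the data}\label{sec3}

\subsection{Two potentials}
Let $\gamma$ be the probability measure proportional to $e^{-|y|^2/4}dy$. Put
$$
Z(\psi)=\sqrt3-\sin\psi-\cos\psi,\qquad c_*=e^{-\pi/3}Z'(\pi/3)\int|\nabla\ph|^2d\gamma>0,\qquad\theta_0=\log(2c_*).
$$
For $p\in\R^2=\mathbb C$ with $|p|>1$, write $p=(1+1/\xi)e^{i\theta}$ and $\psi=\xi-\theta-\theta_0$. Define
$$
V(p)=\chi_0(\xi-\xi_1)\,e^{-\xi}Z(\psi)\quad\mbox{if }|p|>1,\qquad V(p)=0\quad\mbox{if }|p|\le1 .
$$
This function is smooth and supported in $\{|p|\le2\}$. Its $C^2$ norm is as small as we wish if $\xi_1$ is large. Let $p^0$ be a point with $\psi=\pi/3$ and $\xi=\xi_0\gg\xi_1$. The constants $\xi_1$ and $\xi_0$ depend only on $\ph$; they are fixed in the proof of Proposition~\ref{rotation}.

Next, let $W(p)=W_0(p_1)W_1(p_2)$. Here $W_0\in C_0^\infty(-\frac34,\frac34)$ is even, with $W_0'\le-1$ on $[\frac18,\frac58]$, and $W_1\in C_0^\infty(-5,5)$ equals $1$ on $[-4,4]$. Let $0\le\zeta\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. For a large parameter $A$, define on $B\times\R^2$
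\begin{equation}\label{U}
U(b,p)=V(p)+A^7\zeta(z)W(p),\qquad z=A^5\big(h(b)-h_\infty-n\kappa A^{-2}\big).
\end{equation}

\subsection{The target}
Let $\Sigma\subset\R^3$ be a smooth embedded sphere containing the unit disc of $\R^2\times\{0\}$, and let $N_0=B\times\Sigma\subset\R^k$. For small $\delta>0$, let $N$ be obtained from $N_0$ by replacing the part over the disc with
\begin{equation}\label{N}
\big\{\big((1+\delta U(b,p))\,b,\ \sqrt\delta\,p,\ 0\big):\ b\in B,\ |\sqrt\delta p|\le1\big\}.
\end{equation}
In the variables $b$ and $q=\sqrt\delta p$, this parametrization converges in $C^1$ to the inclusion as $\delta\to0$. Its second derivatives are $\lesssim A^7$ once $\delta$ is small depending on $A$. So the second fundamental form of $N$ is $\lesssim A^7$, and its reach is $\gtrsim A^{-7}$. For large $A$, the radius $r_0=A^{-8}$ is therefore admissible.

In the coordinates~\eqref{N}, the data are
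$$
\mathcal U=\big\{(b_0,p_0):\ \|b_0-\ph\|<\sigma,\ \ \sup h(b_0)<h_\infty+\sigma,\ \ \|p_0-p^0\|_{C^1}<\sigma\big\}.
$$
This set is open in $C^1_b(\R^d;N)$. For large $R$ it contains the map $b_0=((1-\chi_0(\rho/R))f(\rho),\omega)$, $p_0=p^0$, which is smooth and constant outside a ball.

Together with three auxiliary parameters $t_0,\tau,\Lambda$, the parameters are chosen in the order
$$
A\mbox{ large};\qquad t_0,\ \tau,\ \sigma,\ \delta\mbox{ small};\qquad\Lambda\mbox{ large};\qquad\ve\to0 .
$$
All estimates are uniform for $u_0\in\mathcal U$.

\subsection{The equation for the planar component}
Write $u=u^\ve=(u',\sqrt\delta P,u'')\in\R^{k-3}\times\R^2\times\R$. Suppose that $P\in[-3,3]^2$, $u''=0$ and $\dist(u,N)<2r_0$. Let $(b,p)$ be the coordinates of $\Pi u$, let $h=h(b)$, and let $\nu=u-\Pi u$, with first component $\nu'$. Since $\nu$ is orthogonal to the $p$-derivatives of~\eqref{N},
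\begin{equation}\label{Pp}
P-p=-(\nu'\cdot b)\,\pd_pU(b,p),\qquad\mbox{so that}\qquad|P-p|\le2r_0|\pd_pU(b,p)|\lesssim A^{-1}.
\end{equation}
As $\nabla F=\chi'\nu$, equation~\eqref{GL} gives the exact identity
\begin{equation}\label{Peq}
\pd_tP-\Delta P=-\lambda\,\pd_pU(b,p),\qquad\lambda=-\ve^{-2}\chi'\,\nu'\cdot b=b\cdot(\pd_t-\Delta)u'.
\end{equation}
The right side is understood to be zero where $\dist(u,N)\ge2r_0$.

By~\eqref{Pp}, $\pd_{p_i}U(b,p)=0$ when $|P_i|=3$. Also, $\nabla F$ has no last component. By the maximum principle, the conditions $P\in[-3,3]^2$ and $u''=0$ hold for all time. Likewise $|u|\lesssim1$, since $\nabla F$ is supported in a fixed ball. Since $|\nabla F|\lesssim1$, it follows that
\begin{equation}\label{crude}
e\lesssim\ve^{-2}\qquad\mbox{for }t\ge\ve^2 .
\end{equation}

\section{The regularized flow away from the core}\label{sec4}

\subsection{Following the shrinker}

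\begin{proposition}\label{follow}
Given $A$, $t_0$ and $\tau$, let $\sigma$ and $\delta$ be small, then $\Lambda$ large, then $\ve$ small. There is $(T_\ve,x_\ve)$ with $|T_\ve-1|+|x_\ve|\le\tau$ such that the following holds for $0\le t\le T_\ve-\Lambda^2\ve^2$, with $\ell=\sqrt{T_\ve-t}$ and $y=(x-x_\ve)/\ell$:
\begin{equation}\label{close}
\dist(u,N)<r_0,\qquad\min_{R\in SO(d)}\|Rb(t,x_\ve+\ell\,\cdot)-\ph\|\le\tau,\qquad\big|\ell^2e-\tfrac12|\nabla\ph(y)|^2\big|\le\tau .
\end{equation}
Moreover $\ell^2|\lambda|\le C_A$, and
\begin{equation}\label{lam}
\big|\ell^2\lambda-|\nabla\ph(y)|^2\big|\le\tau\qquad\mbox{if }t\ge t_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $M=4e^S(\|\nabla\ph\|_\infty+1)^2$. Starting from $(0,0,1,\mathrm{Id})$, we construct $(t^j,x^j,\ell_j,R_j)$ such that
\begin{equation}\label{ind}
\|R_jb(t^j,x^j+\ell_j\,\cdot)-\ph\|\le\sigma,\qquad e\le\tfrac12M\ell_j^{-2}\quad\mbox{for }t\le t^j.
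\end{equation}
Assume that~\eqref{ind} holds with $\ell_j\ge\Lambda\ve/2$. Put $T^j=t^j+\ell_j^2$ and $t^{j+1}=T^j-e^{-S}\ell_j^2$. As long as $t\le t^{j+1}$ and $e\le M\ell_j^{-2}$, Lemma~\ref{reduction} applies after rescaling by $\ell_j$. It shows that the rescaled $R_jb$ satisfies the hypotheses of Lemma~\ref{onestep} with $\sigma'\le C_A\delta+o(1)$, where $o(1)\to0$ as $\Lambda\to\infty$. We arrange that $\sigma'\ll\sigma$. Then $|\nabla b|^2\le\frac14M\ell_j^{-2}$, and Lemma~\ref{reduction} improves the bound on $e$ to $\frac12M\ell_j^{-2}$. So these bounds persist up to $t^{j+1}$. The second part of Lemma~\ref{onestep} gives~\eqref{ind} for $j+1$, with
$$
|x^{j+1}-x^j|+|e^{S/2}\ell_{j+1}-\ell_j|\lesssim\sigma\ell_j,\qquad|T^{j+1}-T^j|\lesssim\sigma\ell_j^2 .
$$

Let $J$ be the last index with $\ell_J\ge\Lambda\ve/2$, and set $(T_\ve,x_\ve)=(T^J,x^J)$. Then $t^{J+1}\ge T_\ve-\Lambda^2\ve^2$. Summing geometric series gives $|T_\ve-T^j|\lesssim\sigma\ell_j^2$ and $|x_\ve-x^j|\lesssim\sigma\ell_j$. Now~\eqref{close} follows from the first part of Lemma~\ref{onestep} and from Lemma~\ref{reduction}, which also bounds $\lambda$. For~\eqref{lam}, apply the last assertion of Lemma~\ref{reduction} on cylinders of radius $\min(\ell_j,\sqrt{t_0}/2)$.
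\end{proof}

\subsection{The far field}
In this subsection we translate $(T_\ve,x_\ve)$ to the origin. With $r=A\sqrt t$, let
$$
\mathcal A=\big\{(t,x):\ \Lambda^4\ve^2\le t\le A^{-2},\ \ r/2\le|x|\le2r\big\}.
$$

\begin{proposition}\label{far}
Let $A$ be large, then $\tau$ and $\delta$ small, then $\Lambda$ large. Assume~\eqref{close} and $\sup h(b_0)\le h_\infty+\tau$.
\begin{itemize}
\item[(i)] For $t\le-\Lambda^2\ve^2$, we have $h<h_\infty+\frac12n\kappa A^{-2}$ everywhere. In particular $\pd_pU(b,p)=\nabla V(p)$.
\item[(ii)] On $\mathcal A$, we have $\dist(u,N)<r_0$ and, with constants independent of $A$,
\begin{gather*}
r^2e\lesssim1,\qquad r^2\lambda\asymp1,\qquad r^2|(\pd_t-\Delta)h|\lesssim1,\\
r|\nabla h|\asymp A^{-2},\qquad\Big|h-h_\infty-\frac{n\kappa t}{|x|^2}\Big|\lesssim A^{-4}.
\end{gather*}
\end{itemize}
\end{proposition}

\begin{proof}
Fix a large $A$. If the statement fails, it fails along a sequence with $\tau_j,\delta_j\to0$ and with $\Lambda_j\to\infty$ as fast as we please. By~\eqref{close}, $e(t',x)\lesssim|x|^{-2}+\tau/|t'|$ for $t'\le-\Lambda^2\ve^2$. Since $d\ge3$, $e^{s\Delta}|x|^{-2}\lesssim|x|^{-2}$. So~\eqref{morrey} gives the scale invariant bound
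\begin{equation}\label{small}
R^{2-d}\int_{B(x,R)}e(t)\lesssim\frac{|t'|}{|x|^2}+\tau\qquad\mbox{for }|t|\le|t'|,\ R^2\le|t'| .
\end{equation}

\step{Step 1: Proof of (i).}
Suppose that the inequality fails at $(t_j,x_j)$. Since $h(\ph)<h_\infty$, \eqref{close} forces $|x_j|/\sqrt{-t_j}\to\infty$.

If $(x_j)$ is bounded, rescale by $|x_j|$. The new $\ve$ tends to zero, and along a subsequence the points converge to $(0,\bar x)$ with $|\bar x|=1$. Take $t'$ small and fixed in~\eqref{small}. Proposition~\ref{compact} then gives uniform convergence near $(0,\bar x)$ to a continuous map. By~\eqref{close}, this map satisfies $h\le h_\infty$ for $t<0$, hence at $(0,\bar x)$. This is a contradiction.

If $|x_j|\to\infty$, translate $x_j$ to the origin instead. Then $e\to0$ locally uniformly for $t<0$, including the initial time. By~\eqref{LEI}, a subsequence converges there to a constant. This constant satisfies $h\le h_\infty$, by the assumption on the data. By~\eqref{small} and Proposition~\ref{compact}, the convergence is locally uniform up to $t=0$. This is again a contradiction.

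\step{Step 2: Proof of (ii).}
Rescale by $r$, so that the time at which (ii) fails becomes $A^{-2}$. The new $\ve$ is at most $\Lambda_j^{-2}$, and~\eqref{close} holds for $-\frac12\le t\le-\Lambda_j^{-2}$. Take $t'=-2A^{-2}$ in~\eqref{small}. By Proposition~\ref{compact}, a subsequence converges locally uniformly, together with its gradient, on
$$
\{-\tfrac12<t<0\}\cup\{|t|<2A^{-2},\ |x|>\tfrac14\}.
$$
The limit is a smooth harmonic map heat flow $\bar b$ into $B$. For $t<0$ it equals $\ph(x/\sqrt{-t})$ up to a rotation, which does not depend on $t$ by uniqueness of Lipschitz solutions.

Apply~\eqref{struwe} with $R\asymp A^{-1}$ and $\sigma\asymp A^{-2}$. This gives $|\nabla\bar b|\lesssim1$ on $\{|x|\ge\frac13,\ t\le A^{-2}\}$, with a constant independent of $A$. Interior parabolic estimates then bound all derivatives of $\bar b$ on $\{\frac12\le|x|\le2,\ 0\le t\le A^{-2}\}$, independently of $A$. Write $\bar b=(\bar h,\bar\omega)$. At $t=0$ we have $\bar b=(h_\infty,x/|x|)$. Moreover $(\pd_t-\Delta)\bar h=\kappa|\nabla\bar\omega|^2$, because $gg'=-\kappa$. Taylor's formula gives
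$$
\bar h=h_\infty+\frac{n\kappa t}{|x|^2}+O(t^2)\ \mbox{ in }C^1_x,\qquad|\nabla\bar b|^2=\frac{n\,g(h_\infty)^2}{|x|^2}+O(t).
$$
So $\bar b$ satisfies the bounds in (ii) at $t=A^{-2}$, with $|\nabla\bar b|^2$ in place of $\lambda$.

If $\Lambda_j$ grows fast enough, Lemma~\ref{reduction} shows that $\nabla b_j\to\nabla\bar b$, $\lambda_j\to|\nabla\bar b|^2$ and $(\pd_t-\Delta)b_j\to(\pd_t-\Delta)\bar b$, uniformly on the annulus. So for large $j$, (ii) holds with the constants for $\bar b$ relaxed by a factor $2$. This is a contradiction.
\end{proof}

\subsection{The slow rotation}

\begin{proposition}\label{rotation}
There are angles $\theta_\ve$ with $|\theta_\ve-\log\log(1/\ve)|\le\frac1{10}$ such that, as $\ve\to0$,
$$
\big\|P(T_\ve-\Lambda^2\ve^2,\ x_\ve+\Lambda\ve\,\cdot)-e^{i\theta_\ve}\big\|_{L^2(\gamma)}\to0 .
$$
\end{proposition}

\begin{proof}
By~\eqref{Peq} and the bound on $\lambda$, $\|P(t_0)-p^0\|_\infty\le\sigma+C_At_0$, which is as small as we wish. For $t_0\le t\le T_\ve-\Lambda^2\ve^2$, use the variables $y$ and $s=-\log(T_\ve-t)$. By Proposition~\ref{far}(i) and~\eqref{lam},
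$$
\pd_sP=\mathcal OP-\tilde\lambda\nabla V(p),\qquad\big|\tilde\lambda-|\nabla\ph|^2\big|\le\tau .
$$
Let $\bar P$ and $\bar\lambda$ be the $\gamma$-averages of $P$ and $\tilde\lambda$, and let $w=\|P-\bar P\|_{L^2(\gamma)}$. Let $\xi,\theta,\psi$ be the coordinates of $\bar P$, with $\theta$ continuous in $s$. We claim that
\begin{equation}\label{boot}
\xi\ge\xi_0-1,\qquad|\psi-\pi/3|\le\tfrac1{100},\qquad w\le e^{-3\xi/4}.
\end{equation}
These inequalities hold strictly at the start. We argue as long as they hold.

\step{Step 1: The fluctuation.}
We have $|D^jV(\bar P)|\lesssim\xi^{2j}e^{-\xi}$. Since $\|D^2V\|_\infty$ is small, \eqref{Pp} gives
$$
|p-\bar P|\le2|P-\bar P|+|\nabla V(\bar P)|,\qquad|\nabla V(p)|\le2|\nabla V(\bar P)|+2\|D^2V\|_\infty|P-\bar P| .
$$
The spectral gap of $\mathcal O$ is $\frac12$. So, for large $\xi_1$, an energy estimate and a Taylor expansion of $\nabla V$ at $\bar P$ give
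\begin{equation}\label{red}
w'\le-\tfrac14w+C\xi^2e^{-\xi},\qquad\bar P'=-\bar\lambda\nabla V(\bar P)+O(e^{-3\xi/2}).
\end{equation}

\step{Step 2: The average.}
Since $Z-Z'=\sqrt3-2\sin\psi$, the second equation becomes
$$
\theta'=\bar\lambda e^{-\xi}\big(Z'(\psi)+O(1/\xi)\big),\qquad
\psi'=\bar\lambda e^{-\xi}\big(\xi^4(\sqrt3-2\sin\psi)+O(1)\big).
$$
Let $\xi_0$ be large. Then $\psi'$ points strictly inwards when $|\psi-\pi/3|=\frac1{100}$. Next $\theta'>0$, so $\xi=\psi+\theta+\theta_0$ stays above $\xi_0-\frac12$. Finally $|\xi'|\lesssim\xi^4e^{-\xi}$, so by~\eqref{red} the difference $w-e^{-3\xi/4}$ decreases whenever it vanishes. This proves~\eqref{boot}.

\step{Step 3: The angle.}
We have $(e^{\theta+\theta_0})'=\bar\lambda e^{-\psi}(Z'(\psi)+O(1/\xi))$. On the range of $\psi$, the logarithmic derivative of $e^{-\psi}Z'(\psi)$ has modulus less than $3$. So for small $\tau$ and large $\xi_0$, the right side lies between $e^{-1/20}c_*$ and $e^{1/20}c_*$. Integrate up to $s_\ve=2\log(1/\Lambda\ve)$. Since $e^{\theta_0}=2c_*$,
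$$
|\theta(s_\ve)-\log\log(1/\ve)|\le\tfrac1{20}+o(1).
$$
In particular $\xi(s_\ve)\to\infty$, so that $|\bar P(s_\ve)|\to1$ and $w(s_\ve)\to0$. Take $\theta_\ve=\theta(s_\ve)$.
\end{proof}

\section{Loss of convergence after the blow up}\label{sec5}

\subsection{The trap}
We translate again $(T_\ve,x_\ve)$ to the origin. Recall the function $z$ from~\eqref{U}.

\begin{proposition}\label{trap}
Let $\ve=\ve_j$ with $j$ large. Then $(-1)^jP_1\ge\frac14$ on $\mathcal A\cap\{|z|\le2\}$.
\end{proposition}

\begin{proof}
We treat even $j$. For odd $j$ the same argument applies to $-P_1$, because $W_0$ is even and $V$ is used only through bounds on its derivatives and the vanishing of $\nabla V$ on the unit circle.

\step{Step 1: Crossing the core.}
The point $p_*=e^{i\theta_\ve}$ has first coordinate at least $\cos\frac1{10}>\frac34$, and $\nabla V(p_*)=0$. Thus $\pd_pU(b,p_*)=0$ for \emph{every} $b\in B$. With~\eqref{Pp}, this gives $|\pd_pU(b,p)|\lesssim A^7|P-p_*|$. Since $|\lambda|\lesssim\ve^{-2}$, equation~\eqref{Peq} implies
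$$
(\pd_t-\Delta)|P-p_*|\le C_A\ve^{-2}|P-p_*|
$$
everywhere. Rescale by $\ve$ and integrate over the fixed time interval $[-\Lambda^2,\Lambda^4]$. At its left end, $P-p_*$ is bounded and tends to zero in $L^2_{\rm loc}$, by Proposition~\ref{rotation}. So it tends to zero locally uniformly at the right end. Hence $P_1\ge\frac34$ on $\mathcal A\cap\{t=\Lambda^4\ve^2\}$ for large $j$.

\step{Step 2: A barrier.}
Choose $z_1>2$ and a smooth even function $\beta\le\frac12$ on $[-z_1,z_1]$, both independent of $A$, such that
$$
\beta\ge\tfrac14\ \mbox{ on }[-2,2],\qquad\beta''>0\ \mbox{ for }1\le|z|\le z_1,\qquad\beta(z_1)<-3 .
$$
For instance, one can let $\beta'$ increase from $-\frac1{20}$ to $-\frac1{40}$ on a long interval $[1,z_1]$. We claim that $P_1>\beta(z)$ on the compact set $\mathcal A\cap\{|z|\le z_1\}$, which implies the proposition.

By Proposition~\ref{far}(ii), $|z|\gtrsim A^3$ when $|x|=r/2$ or $|x|=2r$. So this set avoids the lateral boundary of $\mathcal A$. The claim holds at $t=\Lambda^4\ve^2$ by Step 1. It holds on $\{|z|=z_1\}$ because $P_1\ge-3$. At a first point of equality we would therefore have
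\begin{equation}\label{touch}
(\pd_t-\Delta)P_1\le(\pd_t-\Delta)\beta(z).
\end{equation}
If $\zeta(z)\ne0$ at this point, then $P_1=\beta(z)\in[\frac14,\frac12]$. By~\eqref{Pp}, $W_0'(p_1)\le-1$ and $W_1(p_2)=1$. In all cases, \eqref{Peq} and Proposition~\ref{far}(ii) thus give
\begin{align*}
r^2(\pd_t-\Delta)P_1&\ge cA^7\zeta(z)-C,\\
r^2(\pd_t-\Delta)\beta(z)&\le CA^5-\beta''(z)\,A^{10}r^2|\nabla h|^2,\qquad\mbox{where }A^{10}r^2|\nabla h|^2\asymp A^6 .
\end{align*}
If $|z|\le1$, the first quantity is $\gtrsim A^7$ and the second is $\lesssim A^6$. If $|z|\ge1$, the first is at least $-C$ and the second is at most $CA^5-cA^6$. Both cases contradict~\eqref{touch} for large $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}
Our estimates are uniform on the open set $\mathcal U$, so we may allow data $u_0^\ve\to u_0$.

\step{Proof of (i).}
Along a subsequence, $(T_\ve,x_\ve)$ converges to some $(T,x_*)$. By Proposition~\ref{follow} and Lemma~\ref{reduction}, a further subsequence of $u^\ve$ converges locally uniformly on $[0,T)\times\R^d$, together with its gradient for $t>0$. The limit solves~\eqref{HM} and satisfies
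$$
\|\nabla u(t)\|_\infty\asymp|\nabla u(t,x_*)|\asymp(T-t)^{-1/2}.
$$
So $u$ is the unique classical solution, and $T$ is its blow up time. By~\eqref{small}, its scaled energy near any $(T,x)$ with $x\ne x_*$ is $\lesssim\tau$ at small scales. Since $\tau$ is chosen after $A$, \eqref{struwe} shows that $x_*$ is the only singular point. Thus $(T,x_*)$ and $u$ do not depend on the subsequence, and the whole family converges.

\step{Proof of (ii).}
Let $t_*=A^{-2}/16$, $t\in(T,T+t_*)$ and $r=A\sqrt{t-T}$. By Proposition~\ref{far}(ii) and the convergence of $(T_\ve,x_\ve)$, for large $j$ there is a point $x$ with $\frac9{10}r\le|x-x_*|\le\frac{11}{10}r$ at which $z=0$ for $u^{\ve_j}(t)$. This point lies well inside the regions $\mathcal A$ of both $u^{\ve_j}$ and $u^{\ve_{j+1}}$.

If $|z|>2$ for $u^{\ve_{j+1}}(t,x)$, the two values of $h$ differ by at least $2A^{-5}$. Otherwise, Proposition~\ref{trap} shows that the two values of $P_1$ differ by at least $\frac12$. Both $h$ and $P_1$ are Lipschitz functions of $u$ near $N$. So in either case
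$$
|u^{\ve_{j+1}}(t,x)-u^{\ve_j}(t,x)|\ge c_N>0 .
$$
Both gradients are $\lesssim1/r$ near $x$. Half of this lower bound therefore persists on a ball of radius $\gtrsim c_Nr$, which gives (ii).

\step{Proof of the corollary.}
By~\eqref{morrey} and~\eqref{LEI}, the family $(u^\ve)_{\ve\le1}$ is bounded in $H^1_{\rm loc}$, hence precompact in $L^2_{\rm loc}$. It depends continuously on $\ve$. So its limit set is compact and connected. By (ii) and Fatou's lemma, it is not a single point. \qed

\appendix

\section{General properties of the regularized flow}

\subsection{Classical estimates}
The following facts can be found in~\cite{Struwe,CS,LW}. The first two hold for solutions of~\eqref{GL} on $\R^d$ with bounded gradient, and for such solutions of~\eqref{HM} if $F$ is replaced by $0$.

The monotonicity formula states that $\Phi(s)=s\,[e^{s\Delta}e(t-s)](x)$ satisfies
\begin{equation}\label{mono}
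\Phi'(s)\ge\ve^{-2}\,[e^{s\Delta}F(u(t-s))](x)\ge0 .
\end{equation}
Consequently, for $t'\le t$,
\begin{equation}\label{morrey}
R^{2-d}\int_{B(x,R)}e(t)\lesssim s\,[e^{s\Delta}e(t')](x),\qquad s=t+R^2-t'.
\end{equation}
The local energy inequality gives
\begin{equation}\label{LEI}
\int_{t'}^t\!\int_{B(x,R)}|\pd_tu|^2\lesssim\int_{B(x,2R)}e(t')+R^{-2}\int_{t'}^t\!\int_{B(x,2R)}e .
\end{equation}
Finally, let $v$ be a smooth harmonic map heat flow on $Q_R(z)$. Assume that $r^{2-d}\int_{B(x,r)}|\nabla v(t)|^2\le\sigma$ whenever $\{t\}\times B(x,r)\subset Q_R(z)$. If $\sigma$ is small, depending on $d$ and on a bound for the second fundamental form of the target, then
\begin{equation}\label{struwe}
|\nabla v(z)|^2\lesssim\sigma R^{-2}.
\end{equation}

\subsection{Reduction to the limiting equations}
Below, a \emph{solution} means a solution of~\eqref{GL} as in Section~\ref{sec3}, possibly rescaled and translated.

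\begin{lemma}\label{reduction}
Let $u$ be a solution starting at $t=0$, with $e\le M$ on $Q_1(z)\cap\{t\ge0\}$. If $Q_1(z)$ meets $\{t=0\}$, assume that $|\nabla p_0|\le1$. Then for small $\ve$, on $Q_{1/2}(z)\cap\{t>0\}$,
\begin{gather}
|\nu|\le C_{A,M}\,\ve^2,\qquad|\lambda|\le C_{A,M},\label{nu}\\
|\pd_tb-\Delta b-\Gamma(b)(\nabla b,\nabla b)|+|\nabla u'-\nabla b|+\big|e-\tfrac12|\nabla b|^2\big|\le C_{A,M}\,\delta+o(1).\label{beq}
\end{gather}
If $Q_1(z)\subset\{t>0\}$, the bound~\eqref{beq} also holds for $|\lambda-|\nabla b|^2|$. The smallness of $\ve$ needed for~\eqref{nu} is independent of $\delta$. The term $o(1)$ tends to zero with $\ve$, for fixed $N$ and $M$.
\end{lemma}

\begin{proof}
We shrink the cylinder slightly at each step. Since $F\le M\ve^2$, we have $|\nu|<r_0$ for small $\ve$, and then $\nabla F=\nu$. The Hessian of $\frac12\dist(\cdot,N)^2$ is at least $-CA^7|\nu|$. Hence
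$$
(\pd_t-\Delta)|\nu|^2\le-2\ve^{-2}|\nu|^2+C_{A,M}|\nu|\le-\ve^{-2}|\nu|^2+C_{A,M}\ve^2 .
$$
Since $\nu=0$ at $t=0$, the maximum principle gives~\eqref{nu}. By~\eqref{Peq}, also $|\nabla P|\le C_{A,M}$. As $D\Pi(u)\nu=0$,
\begin{equation}\label{split}
(\pd_t-\Delta)\Pi u=-D^2\Pi(u)(\nabla u,\nabla u),\qquad(\pd_t-\Delta+\ve^{-2})\nu=D^2\Pi(u)(\nabla u,\nabla u).
\end{equation}
Interpolation gives $\nabla\nu=o(1)$, hence $|\nabla p|\le C_{A,M}+o(1)$. This bounds the last two terms in~\eqref{beq}. It also shows that $(\pd_t-\Delta)\Pi u$ is, up to $o(1)$, a normal vector to $N$ of length at most $C_{A,M}$.

Let $\varrho=1+\delta U(b,p)$ and $\lambda'=b\cdot(\pd_t-\Delta)(\varrho b)$. Since $|b|=1$, $\lambda'=\varrho|\nabla b|^2+(\pd_t-\Delta)\varrho$. Taking scalar products with the tangent vectors of~\eqref{N}, we get
\begin{gather*}
\pd_tp-\Delta p=-\lambda'\pd_pU+o(1),\\
\varrho^2\big(\pd_tb-\Delta b-\Gamma(b)(\nabla b,\nabla b)\big)=2\varrho\nabla\varrho\cdot\nabla b-\delta\lambda'\nabla_BU+o(1).
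\end{gather*}
This proves~\eqref{beq}. It also shows that $|(\pd_t-\Delta)\varrho|$, and hence $|\lambda'-|\nabla b|^2|$, is at most $C_{A,M}\delta+o(1)$.

Away from $t=0$, $\nabla u$ is H\"older continuous uniformly in $\ve$, by~\eqref{nu}. The second equation in~\eqref{split} then gives $\ve^{-2}\nu=D^2\Pi(u)(\nabla u,\nabla u)+o(1)$. Therefore $\lambda=\lambda'+o(1)$.
\end{proof}

\subsection{Compactness}
The usual small energy threshold for~\eqref{GL} degenerates with the curvature of $N$ and with $r_0$, and it is far below $A^{-2}$. The next two results avoid this loss. In both, $C_0$ is given and $A$ is large depending on $C_0$. Let $F_0$ be the potential associated with $N_0$ and $r_0=A^{-8}$.

\begin{lemma}\label{liouville}
Let $u$ solve on $(-\infty,0]\times\R^d$ either~\eqref{GL} with potential $F_0$, or the harmonic map heat flow into $N_0$. Assume that $|u|\le C_0$, that $e$ is bounded, and that $R^{2-d}\int_{B(x,R)}e(t)\le C_0A^{-2}$ for all $t,x,R$. Then $e\equiv0$.
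\end{lemma}

\begin{proof}
By~\eqref{LEI} and Poincar\'e's inequality, the mean square oscillation of $u$ on every cylinder is $\lesssim A^{-2}$.

\step{Step 1: A starting scale.}
We find $R_0$ with two properties. First, the oscillation of $u$ on every $Q_{R_0}$ is $o(1)$ as $A\to\infty$. Second, for $R\ge R_0$ the mean of $u$ on every $Q_R$ is within $C/A$ of $N_0$. For the harmonic map heat flow, any small $R_0$ will do.

For~\eqref{GL}, rescale so that $\ve=1$ and take $R_0=1/r_0$. Now $u$ is H\"older continuous uniformly in $A$, so its oscillation on unit cylinders is $o(1)$. Comparing means on dyadic cylinders, its oscillation on $Q_{R_0}$ is at most $o(1)+CA^{-1}\log R_0=o(1)$. For $R\ge R_0$, the mean of $F_0(u)$ on $Q_R$ is $\lesssim A^{-2}r_0^2$. So $\dist(u,N_0)\le r_0$ on at least half of $Q_R$, which gives the second property.

\step{Step 2: Larger scales.}
Let $\Pi_0$ be the projection on $N_0$. For $u_*\in N_0$, set $\Psi(u)=|\Pi_0u-u_*|^2+|u-\Pi_0u|^2$. Its Hessian at $u_*$ is $2\,\mathrm{Id}$, and $\nabla\Psi\cdot\nabla F_0\ge0$. Along $N_0$, $\nabla\Psi$ is tangent. So there is $\varrho_0>0$, depending only on $N_0$, such that
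\begin{equation}\label{convex}
\Psi(u)\asymp|u-u_*|^2,\qquad(\pd_t-\Delta)\Psi(u)\le-|\nabla u|^2\qquad\mbox{wherever }|u-u_*|\le\varrho_0 .
\end{equation}
Suppose that $R\ge R_0$ and that the oscillation of $u$ on every $Q_R$ is at most a small multiple of $\varrho_0$. Given $Q_{4R}$, choose $u_*$ nearest to the mean of $u$. Then~\eqref{convex} holds on $Q_{4R}$, and the mean value inequality gives $|u-u_*|\lesssim1/A$ on $Q_{2R}$. By induction, the total oscillation of $u$ is $\lesssim1/A$. So~\eqref{convex} holds everywhere with a single $u_*$.

\step{Step 3: Conclusion.}
Since $\Psi(u)$ is bounded, \eqref{convex} gives $\int_0^\infty[e^{s\Delta}|\nabla u(t-s)|^2](x)\,ds<\infty$. Since $\Phi$ is bounded, \eqref{mono} gives the same for the potential energy. Thus $\int_0^\infty\Phi(s)\,ds/s<\infty$. As $\Phi$ is nonnegative and nondecreasing, it vanishes.
\end{proof}

\begin{proposition}\label{compact}
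Let $u_j$ be solutions with $\ve_j\to0$ and $\delta_j\to0$. Let $\Omega$ be an open set of space-time at a positive distance from their initial times. Assume that, for some $R_1>0$,
$$
R^{2-d}\int_{B(x,R)}e_j(t)\le C_0A^{-2}\qquad\mbox{for }(t,x)\in\Omega,\ R\le R_1 .
$$
Then $e_j$ is locally bounded in $\Omega$, uniformly in $j$. A subsequence of $u_j$ converges locally uniformly, together with its gradient, to a smooth harmonic map heat flow into $B\times\{0\}$.
\end{proposition}

\begin{proof}
Suppose first that $e_j$ is locally bounded. By~\eqref{nu}, $\ve_j^{-2}F(u_j)\to0$, and $(\pd_t-\Delta)u_j$ is locally bounded and normal to $N$ at $\Pi u_j$. This gives compactness of $u_j$ and $\nabla u_j$. Since $N\to N_0$ in $C^1$, the heat operator of the limit is normal to $N_0$. The limit takes values in $B\times\{0\}$ because $P$ is bounded. So it is a harmonic map heat flow with locally bounded gradient, hence smooth.

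If $e_j$ is not locally bounded, Schoen's point selection argument gives $z_j$ in a compact subset of $\Omega$ and $L_j\to\infty$ such that
$$
\ell_j=e_j(z_j)^{-1/2}\to0,\qquad e_j\le4\ell_j^{-2}\quad\mbox{on }Q_{L_j\ell_j}(z_j).
$$
Rescale by $\ell_j$ around $z_j$. By~\eqref{crude}, we may assume that $\ve_j/\ell_j$ has a finite limit $\bar\ve$. If $\bar\ve=0$, the previous paragraph yields an ancient harmonic map heat flow in the limit. If $\bar\ve>0$, we obtain an ancient solution of~\eqref{GL} with potential $F_0$, since $F\to F_0$ in $C^1$. In both cases the limit has $e(0,0)=1$ and satisfies the hypotheses of Lemma~\ref{liouville}. This is a contradiction.
\end{proof}

\end{document}
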